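# Calabi–Yau structures on $S^3\times S^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $S^3\times S^3$ carries a complex structure with holomorphically trivial canonical bundle, and in fact infinitely many. Such structures were known on connected sums of two or more copies of $S^3\times S^3$. It follows that a closed 2-connected six-manifold has one unless it is $S^6$. The examples are explicit: divide $\mathbb C^3$ by a group of volume-preserving affine maps, remove one elliptic curve, and put a Hopf surface in its place. This surgery is a three-dimensional version of the **Hopf transform** of Abasheva and Déev.

**Contents.** 1. Introduction. 2. Hopf transforms of threefolds. 3. An affine threefold with little homology. 4. Complex structures on $S^3\times S^3$.

## 1. Introduction

By a *Calabi–Yau threefold* we mean a compact connected complex threefold with a nowhere vanishing holomorphic 3-form $\Omega$. No Kähler metric is required. The form $\Omega$ is closed and $\int\Omega\wedge\bar\Omega\ne0$, so $b_3\ge2$. The simplest six-manifold that passes this test is $S^3\times S^3$. To our knowledge, it has remained open whether it has a Calabi–Yau structure. The nearest known examples are the following.

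* Calabi and Eckmann [CE] made $S^3\times S^3$ into a principal elliptic bundle over $\mathbb P^1\times\mathbb P^1$. Its canonical bundle is the pullback of $\mathcal O(-2,-2)$, which is non-trivial.
* Following an idea of Clemens, one can contract rational curves in a projective Calabi–Yau threefold and smooth the resulting nodes. This gives Calabi–Yau structures on $\#_n(S^3\times S^3)$ for all $n\ge2$ [Fr, LT]. The smoothing criterion requires a homological relation among the curves. Such a relation raises $b_3$, so the method does not reach $n=1$.
* Fine and Panov [FP] used hyperbolic orbifolds to find infinitely many Calabi–Yau structures on $2(S^3\times S^3)\#(S^2\times S^4)$.
* Some compact quotients of $\mathrm{SL}_2(\mathbb C)$ have the Betti numbers of $S^3\times S^3$ [CDP, Example 4.6]. Their fundamental groups are infinite.

We supply the missing case.

**Theorem A** (Corollary 4.1.3, Theorem 4.2.3).

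1. *The manifold $S^3\times S^3$ admits infinitely many pairwise non-biholomorphic complex structures with holomorphically trivial canonical bundle.*
2. *A closed 2-connected smooth six-manifold admits a Calabi–Yau structure if and only if it is not diffeomorphic to $S^6$.*

The construction rests on an observation of Abasheva and Déev [AD]. The punctured neighbourhood of an elliptic curve in a flat line bundle can be completed in many ways, each collapsing a different circle. Their Hopf transform trades one completion for another, and they use it to produce algebraic structures on open surfaces.

We apply this idea to an elliptic curve in a threefold, with normal bundle $L\oplus L^{-1}$. The new completion adds a Hopf surface, and the volume form acquires neither a zero nor a pole along it. Topologically, the operation kills one loop on the curve together with the homology class of the curve.

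We therefore need a Calabi–Yau threefold $Y$ with an elliptic curve $E$ such that $[E]$ generates $H_2(Y;\mathbb Z)$ and one loop on $E$ normally generates $\pi_1(Y)$. We find one among mapping tori. The fibre is the nilmanifold of the free nilpotent group of class three on two generators, and the monodromy is a perturbation of that of the trefoil knot.

Several ingredients have precedents. Surgeries exchanging an elliptic curve for a Hopf surface occur in Tsuji's work on $S^3\times S^3$ [Ts] and among the flips of Bosio and Meersseman [BM]. Killing the fundamental group of a mapping torus by surgery on a section is the method of Cappell and Shaneson [CS]. A finite cover of $Y$ is a nilmanifold with an invariant complex structure of the kind studied by Salamon [Sa]. Accounts of the recently announced complex structure on $S^6$ suggested looking among torus fibrations over $\mathbb P^1$, though nothing from that construction is used.

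Varying the perturbation gives infinitely many homotopy types with the same minimal Betti numbers.

**Theorem B** (Theorems 4.1.2 and 4.2.3). *For every $\ell\ge1$ there is an open complex threefold with infinitely many pairwise non-biholomorphic compactifications $X$ of the following kind. The boundary is a smooth Hopf surface, and $X$ is a simply connected Calabi–Yau threefold with*
$$H_2(X;\mathbb Z)\simeq\mathbb Z/\ell,\qquad b_3(X)=2 .$$

In Section 2 we define the Hopf transform of a threefold and compute its effect on topology (Proposition 2.2.2). In Section 3 we construct $Y$ and $E$ and find the class of $E$ (Proposition 3.3.3). Section 4 contains the proofs of both theorems and ends with two questions. Homology has integer coefficients throughout, and $[g,h]=ghg^{-1}h^{-1}$.

## 2. Hopf transforms of threefolds

### 2.1. Two completions of one open threefold

**2.1.1.** Fix $\delta,\tau\in\mathbb C$, linearly independent over $\mathbb R$, and a real number $0<\theta<1$. Consider the commuting automorphisms of $\mathbb C^3$
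$$
s(z,w,u)=(z,\ w+\delta,\ u),\qquad t(z,w,u)=(e^{2\pi i\theta}z,\ w+\tau,\ e^{-2\pi i\theta}u).\tag{1}
$$
The quotient $T=\mathbb C^3/\langle s,t\rangle$ is the total space of a flat bundle $L\oplus L^{-1}$ over the elliptic curve $E=\mathbb C/(\mathbb Z\delta+\mathbb Z\tau)$. We identify $E$ with the zero section $\{z=u=0\}$. The form $dz\wedge dw\wedge du$ descends to $T$. So does $\rho=\max(|z|,|u|)$, which is proper and vanishes exactly on $E$.

**2.1.2.** Put
$$\alpha=e^{-2\pi i\theta\delta/\tau},\qquad\beta=e^{-2\pi i(1-\theta)\delta/\tau}.$$
Since $\delta/\tau\notin\mathbb R$ and $0<\theta<1$, the numbers $|\alpha|,|\beta|$ are both smaller than one or both larger than one. Hence
$$H=(\mathbb C^2-\{0\})/\langle\operatorname{diag}(\alpha,\beta)\rangle$$
is a Hopf surface, diffeomorphic to $S^1\times S^3$. The total space of its canonical bundle is
$$K=\big((\mathbb C^2-\{0\})\times\mathbb C\big)\big/\big\langle(p,q,r)\mapsto(\alpha p,\ \beta q,\ (\alpha\beta)^{-1}r)\big\rangle .$$
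We identify $H$ with the zero section $\{r=0\}$. The form $dp\wedge dq\wedge dr$ descends to $K$.

**Lemma 2.1.3.** *The formulas*
$$
p=z\,e^{-2\pi i\theta w/\tau},\qquad q=u\,e^{-2\pi i(1-\theta)w/\tau},\qquad r=e^{2\pi iw/\tau}\tag{2}
$$
*define a biholomorphism $T-E\simeq K-H$ with the following properties.*

1. *$dp\wedge dq\wedge dr=\frac{2\pi i}{\tau}\,dz\wedge du\wedge dw$.*
2. *The function $\rho$ extends to a continuous proper function on $K$ that vanishes exactly on $H$.*
3. *The map $\pi_1(T-E)=\langle s,t\rangle\to\pi_1(K)\simeq\mathbb Z$ sends $t$ to zero and $s$ to a generator.*

*Proof.* The functions (2) are $t$-invariant. They identify the quotient of $\{(z,u)\ne0\}$ by $\langle t\rangle$ with $(\mathbb C^2-\{0\})\times\mathbb C^*$. The map $s$ multiplies them by $\alpha$, $\beta$, $(\alpha\beta)^{-1}$ respectively. This proves the biholomorphism and (3).

The product of the three exponentials in (2) is $1$, which gives (1).

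Finally, $\rho=\max(|p||r|^{\theta},|q||r|^{1-\theta})$. On a compact fundamental domain for $H$, the function $\max(|p|,|q|)$ is bounded away from zero. There a bound on $\rho$ gives a bound on $|r|$, which proves (2). ∎

### 2.2. The surgery

**Definition 2.2.1.** Let $(Y,\Omega)$ be a Calabi–Yau threefold. Suppose that an elliptic curve $E\subset Y$ has a neighbourhood identified with $U=\{\rho<\varepsilon\}\subset T$, so that $E$ is the zero section and $\Omega=dz\wedge dw\wedge du$. Put $W=\{\rho<\varepsilon\}\subset K$. The **Hopf transform of $Y$ in $E$ along $t$** is the threefold
$$X=(Y-E)\cup W,$$
where $U-E$ is glued to $W-H$ by (2).

**Proposition 2.2.2.** *The Hopf transform $X$ is a Calabi–Yau threefold, and $X-H=Y-E$. Moreover:*

1. *$\chi(X)=\chi(Y)$;*
2. *$\pi_1(X)$ is the quotient of $\pi_1(Y)$ by the normal closure of $t$;*
3. *if $t$ has infinite order in $H_1(Y)$, then $H_2(X)\simeq H_2(Y)/\mathbb Z[E]$.*

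*Proof.* **Step 1.** The function $\rho$ separates points of $H$ from points of $Y-E$, so $X$ is Hausdorff. It is the union of the compact sets $Y-\{\rho<\varepsilon/2\}$ and $\{\rho\le\varepsilon/2\}\subset W$. By Lemma 2.1.3(1), the form $\Omega$ extends over $H$ without zeros. Claim (1) holds because $\chi(E)=\chi(H)=0$.

**Step 2.** The curve $E$ has real codimension four. Hence the inclusions $Y-E\subset Y$ and $U-E\subset U$ induce isomorphisms on $\pi_1$, $H_1$ and $H_2$. The set $W$ is a disc bundle over $H$, so $\pi_1(W)=\mathbb Z$ and $H_2(W)=0$. Claim (2) now follows from van Kampen's theorem and Lemma 2.1.3(3).

**Step 3.** With these identifications, the Mayer–Vietoris sequence of $X$ reads
$$
\mathbb Z[E]\to H_2(Y)\to H_2(X)\to\mathbb Zs\oplus\mathbb Zt\to H_1(Y)\oplus H_1(W).
$$
The kernel of the map to $H_1(W)$ is $\mathbb Zt$. If $t$ has infinite order in $H_1(Y)$, the last arrow is therefore injective. This proves (3). ∎

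## 3. An affine threefold with little homology

### 3.1. A nilpotent group of affine maps

**3.1.1.** Define a product on $\mathbb C^3$ by
$$
(a,b,c)\cdot(z,w,u)=\Big(z+a,\ \ w+b+\bar az,\ \ u+c+\bar aw+\tfrac12\bar a^2z\Big).\tag{3}
$$
Left multiplication by $(a,b,c)$ is a complex affine map. Its linear part is $\exp(\bar aN)$, where $N(z,w,u)=(0,z,w)$. It follows that (3) is a group law. We call the resulting real Lie group $G$, and regard its elements as biholomorphisms of $\mathbb C^3$. They preserve $dz\wedge dw\wedge du$.

Commutators in $G$ have $a=0$, and
$$
[(a,b,c),(0,b',c')]=(0,0,\bar ab').\tag{4}
$$
Thus $G$ is nilpotent of class three, and the elements $(0,0,c)$ are central.

The function $f(z,w,u)=\operatorname{Re}w-\frac12|z|^2$ is a homomorphism $G\to\mathbb R$. We denote its kernel by $G_0$.

**3.1.2.** From now on, fix an integer $\ell\ge1$ and put
$$
\zeta=e^{\pi i/3},\qquad \delta=\zeta-\bar\zeta=i\sqrt3,\qquad\tau=\ell\zeta+\delta/6 .
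$$
We will use the identities $\bar\zeta=1-\zeta=-\zeta^2$ and $\delta=2\zeta-1=\zeta(1+\zeta)$. Note that $\operatorname{Re}\tau=\ell/2\neq0$.

Let $s,t$ be the maps (1) with $\theta=1/6$. Then
$$s=(0,\delta,0)\in G_0,\qquad t(z,w,u)=(\zeta z,\ w+\tau,\ \bar\zeta u).$$
The linear part of $t$ conjugates $N$ to $\bar\zeta N$, so $t$ normalizes $G$. Evaluating at the origin, we find that $\varphi(g)=tgt^{-1}$ is given by
$$
\varphi(a,b,c)=\big(\zeta a,\ b,\ \bar\zeta(c-\bar a\tau)\big).\tag{5}
$$

### 3.2. The lattice

**3.2.1.** Consider the elements
$$x=(1,\zeta,0),\qquad y=\varphi(x)=(\zeta,\zeta,-\bar\zeta\tau).$$
Both lie in $G_0$. Let $\Gamma\subset G_0$ be the subgroup they generate.

**Lemma 3.2.2.** *The following relations hold:*
$$
s=yx^{-1}y^{-1}x,\qquad[x,s]=(0,0,\delta),\qquad[y,s]=(0,0,\bar\zeta\delta),\qquad\varphi(y)=y\,[x,s]^{\ell}\,x^{-1}.
$$

*Proof.* By (3), both $yx$ and $xs^{-1}y$ equal $(1+\zeta,\ 1+\zeta,\ 1-\zeta/2-\bar\zeta\tau)$. This is the first relation. The next two follow from (4).

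By (5) we have $\varphi(y)=(\zeta^2,\zeta,2\zeta\tau)$. Therefore
$$\varphi(y)\,x=(\zeta,\ \zeta,\ 2\zeta\tau-\zeta^2/2)=y\cdot(0,0,d),\qquad d=(1+\zeta)\tau-\zeta^2/2 .$$
Since $(1+\zeta)\delta/6=\zeta^2/2$ and $(1+\zeta)\zeta=\delta$, we get $d=\ell\delta$. ∎

**3.2.3.** Let $F$ be the free group on $\xi,\eta$, with lower central series $F=F_1\supset F_2\supset\cdots$. Put $\sigma=\eta\xi^{-1}\eta^{-1}\xi$, so that $\sigma\equiv[\xi,\eta]$ modulo $F_3$.

The direct sum of the groups $F_j/F_{j+1}$ is the free Lie ring on $\xi,\eta$ [MKS, Ch. 5]. In particular, these groups are free abelian. For $j=1,2,3$ they have the bases $\{\xi,\eta\}$, $\{\sigma\}$ and $\{[\xi,\sigma],[\eta,\sigma]\}$. For $j=4$ a basis is
$$
e_1=[\xi,[\xi,\sigma]],\qquad e_2=[\xi,[\eta,\sigma]]=[\eta,[\xi,\sigma]],\qquad e_3=[\eta,[\eta,\sigma]].
$$
The two expressions for $e_2$ agree modulo $F_5$ by the Jacobi identity.

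**Lemma 3.2.4.** *The map $\xi\mapsto x$, $\eta\mapsto y$ induces an isomorphism $F/F_4\simeq\Gamma$. The subgroup $\Gamma\subset G_0$ is discrete and cocompact, and $\varphi(\Gamma)=\Gamma$.*

*Proof.* The map factors through $F/F_4$ because $G$ has class three. Every element of $F/F_4$ is uniquely of the form $\xi^{k_1}\eta^{k_2}\sigma^{k_3}[\xi,\sigma]^{k_4}[\eta,\sigma]^{k_5}$. Its image is
$$
x^{k_1}y^{k_2}\cdot\big(0,\ k_3\delta,\ (k_4+k_5\bar\zeta)\delta\big).\tag{6}
$$
The first coordinate of (6) is $k_1+k_2\zeta$. So the image determines $k_1,k_2$, and then $k_3,k_4,k_5$. This proves injectivity.

The series $G_0\supset G_0\cap\{a=0\}\supset\{a=b=0\}\supset\{1\}$ has successive quotients $\mathbb C$, $\mathbb R\delta$, $\mathbb C$. By (6), the group $\Gamma$ cuts out the lattices $\mathbb Z[\zeta]$, $\mathbb Z\delta$, $\delta\mathbb Z[\zeta]$ in them. Hence $\Gamma$ is discrete and cocompact.

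Lemma 3.2.2 shows that $\varphi(\Gamma)\subset\Gamma$. Conversely, $\varphi(\Gamma)$ contains $y$ and $\varphi(y)$. It also contains the central subgroup $\{(0,0,c):c\in\delta\mathbb Z[\zeta]\}$, which $\varphi$ preserves by (5). By the last relation of Lemma 3.2.2, it contains $x$. ∎

**Proposition 3.2.5.** *The group $\Pi=\langle\Gamma,t\rangle=\Gamma\rtimes_\varphi\mathbb Z$ acts freely, properly discontinuously and cocompactly on $\mathbb C^3$. The quotient $Y=\mathbb C^3/\Pi$ is an aspherical Calabi–Yau threefold with $\chi(Y)=0$.*

*Proof.* The map $(g,\lambda)\mapsto g\cdot(0,\lambda,0)$ is a diffeomorphism $G_0\times\mathbb R\to\mathbb C^3$, under which $f=\lambda$. Hence $\mathbb C^3/\Gamma\simeq(\Gamma\backslash G_0)\times\mathbb R$, with compact first factor.

The map $t$ normalizes $\Gamma$ and increases $f$ by $\ell/2$. So $\langle t\rangle$ acts on $\mathbb C^3/\Gamma$ freely and properly, and the quotient is a compact manifold fibred over a circle. The form $dz\wedge dw\wedge du$ is $\Pi$-invariant. ∎

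### 3.3. The elliptic curve and its class

**Lemma 3.3.1.** *The image $E\subset Y$ of the line $\{z=u=0\}$ is an embedded elliptic curve with $\pi_1(E)=\langle s,t\rangle$. It has a neighbourhood as in Definition 2.2.1.*

*Proof.* The map $t$ preserves the line. An element $(a,b,c)\in\Gamma$ sends it to $\{(a,\ w+b,\ \bar aw+c):w\in\mathbb C\}$. This set meets the original line only if $a=c=0$. In that case the element is a power of $s$, by (6).

Thus the covering $T=\mathbb C^3/\langle s,t\rangle\to Y$ is injective on the zero section. The zero section is compact, so the covering is injective on some neighbourhood $\{\rho<\varepsilon\}$. ∎

**3.3.2.** We use Hopf's formula [Br, II.5]. If $Q=P/R$ with $P$ free, then
$$H_2(Q)=(R\cap[P,P])/[P,R],$$
naturally in the presentation. In particular, $H_2(\Gamma)=F_4/F_5$.

Two commuting elements of $Q$ define a homomorphism $\mathbb Z^2\to Q$. By naturality, the image of a generator of $H_2(\mathbb Z^2)$ is represented by the commutator of their lifts to $P$.

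**Proposition 3.3.3.** *We have $H_1(Y)=\mathbb Zt$ and $H_2(Y)\simeq\mathbb Z$. The class $[E]$ is $\ell$ times a generator.*

*Proof.* **Step 1.** Since $Y$ is aspherical, $H_*(Y)=H_*(\Pi)$. The Wang sequence of $\Pi=\Gamma\rtimes\mathbb Z$ is
$$
H_2(\Gamma)\xrightarrow{\varphi-1}H_2(\Gamma)\to H_2(\Pi)\to H_1(\Gamma)\xrightarrow{\varphi-1}H_1(\Gamma)\to H_1(\Pi)\to\mathbb Z\to0 .
$$
The first coordinate identifies $H_1(\Gamma)$ with $\mathbb Z[\zeta]$. There $\varphi-1$ acts as the unit $\zeta-1$. Hence
$$H_1(\Pi)=\mathbb Zt,\qquad H_2(\Pi)=H_2(\Gamma)/(\varphi-1)H_2(\Gamma).$$

**Step 2.** Put $\kappa=[\xi,\sigma]^\ell\in F_3$. By Lemma 3.2.2, the automorphism $\varphi$ lifts to the endomorphism
$$\Phi\colon F\to F,\qquad\Phi(\xi)=\eta,\qquad\Phi(\eta)=\eta\kappa\xi^{-1}.$$
On the graded Lie ring, $\Phi$ acts by $\xi\mapsto\eta$ and $\eta\mapsto\eta-\xi$, and it fixes $\sigma$. Therefore it acts on $F_4/F_5$ by
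$$
e_1\mapsto e_3,\qquad e_2\mapsto e_3-e_2,\qquad e_3\mapsto e_3-2e_2+e_1 .
$$
Passing to the quotient by the image of $\varphi-1$ imposes exactly the relations $e_1=e_3=2e_2$. So $H_2(\Pi)$ is infinite cyclic with generator $e_2$.

**Step 3.** Write $\Pi=P/R$, where $P$ is the free group on $\xi,\eta,t$. By 3.3.2, the class $\pm[E]$ is represented by $\sigma^{-1}t\sigma t^{-1}$.

Modulo $[P,R]$, all elements of $R$ are central. Hence $t\xi t^{-1}$ and $t\eta t^{-1}$ differ from $\Phi(\xi)$ and $\Phi(\eta)$ by central factors. Both exponent sums of the word $\sigma$ vanish, so these factors cancel and
$$t\sigma t^{-1}\equiv\Phi(\sigma)\pmod{[P,R]}.$$
In the free group $F$ we compute
$$
\Phi(\sigma)=\eta\kappa\xi^{-1}\eta^{-1}\xi\kappa^{-1},\qquad\sigma^{-1}\Phi(\sigma)=[\xi^{-1}\eta\xi,\ \kappa].
$$
The last element lies in $F_4$. Modulo $F_5$ it equals $[\eta,\kappa]=\ell e_2$. Thus $[E]=\pm\ell e_2$. ∎

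## 4. Complex structures on $S^3\times S^3$

### 4.1. Topology of the transforms

**4.1.1.** For $k\in\mathbb Z$ put $t_k=ts^k$ and $\tau_k=\tau+k\delta$. The pair $(s,t_k)$ generates $\pi_1(E)$. It has the form (1) with $\theta=1/6$ and with $\tau_k$ in place of $\tau$. Let $X_k$ be the Hopf transform of $Y$ in $E$ along $t_k$.

All the $X_k$ compactify the same open threefold $Y-E$. The boundary of $X_k$ is the Hopf surface
$$
\mathcal H_k=(\mathbb C^2-\{0\})/\langle\operatorname{diag}(\alpha_k,\alpha_k^5)\rangle,\qquad\alpha_k=e^{-\pi i\delta/(3\tau_k)} .
$$

**Theorem 4.1.2.** *Each $X_k$ is a simply connected Calabi–Yau threefold with $H_2(X_k)\simeq\mathbb Z/\ell$ and $b_3(X_k)=2$.*

*Proof.* We apply Proposition 2.2.2. The group $\pi_1(X_k)$ is the quotient of $\Pi$ by the normal closure of $t_k$. Since $\Gamma$ and $t_k$ generate $\Pi$, this is a quotient of $\Gamma$, so it is nilpotent.

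The element $s$ is a commutator, so $t_k$ generates $H_1(\Pi)=\mathbb Z$. Hence $\pi_1(X_k)$ has trivial abelianization. A nilpotent group with trivial abelianization is trivial.

As $t_k$ has infinite order in $H_1(Y)$, Proposition 3.3.3 gives
$$H_2(X_k)\simeq H_2(Y)/\mathbb Z[E]\simeq\mathbb Z/\ell .$$
By Poincaré duality, $b_1=b_2=b_4=b_5=0$. Finally, $\chi(X_k)=\chi(Y)=0$ forces $b_3=2$. ∎

**Corollary 4.1.3.** *For $\ell=1$, every $X_k$ is diffeomorphic to $S^3\times S^3$. A closed 2-connected smooth six-manifold admits a Calabi–Yau structure if and only if it is not diffeomorphic to $S^6$.*

*Proof.* By the classification of Smale and Wall [Wa], a closed 2-connected smooth six-manifold is diffeomorphic to $\#_n(S^3\times S^3)$, where $2n=b_3$ and $n=0$ means $S^6$. For $\ell=1$, Theorem 4.1.2 and the Hurewicz theorem show that $X_k$ is 2-connected, with $n=1$.

The cases $n\ge2$ are due to Friedman and Lu–Tian [Fr, LT]. The case $n=0$ is impossible, because a Calabi–Yau threefold has $b_3\ge2$. ∎

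### 4.2. Distinguishing the transforms

**4.2.1.** We tell the $X_k$ apart by the Hopf surfaces they contain. The group $\Pi$ acts on the coordinate $z$ through the discrete group of maps $z\mapsto\zeta^jz+a$ with $a\in\mathbb Z[\zeta]$.

Consequently, the image $S_{z_0}\subset Y$ of the plane $\{z=z_0\}$ is a smooth compact surface with universal cover $\mathbb C^2$. Among these surfaces, only $S_0$ meets $E$.

**Lemma 4.2.2.** *Every irreducible compact surface $D\subset Y$ is one of the $S_{z_0}$.*

*Proof.* The forms
$$
\omega_1=dz,\qquad\omega_2=dw-\bar z\,dz,\qquad\omega_3=du-\bar z\,dw+\tfrac12\bar z^2dz
$$
are a $G$-invariant frame of $(1,0)$-forms. The map $t$ multiplies them by $\zeta,1,\bar\zeta$ respectively. They satisfy
$$d\omega_1=0,\qquad d\omega_2=\omega_1\wedge\bar\omega_1,\qquad d\omega_3=\omega_2\wedge\bar\omega_1 .$$
The 3-forms $\omega_3\wedge\omega_1\wedge\bar\omega_2$ and $\omega_2\wedge\omega_3\wedge\bar\omega_3$ therefore descend to $Y$. Up to sign, the $(2,2)$-components of their differentials are $\omega_1\wedge\omega_j\wedge\bar\omega_1\wedge\bar\omega_j$ for $j=2$ and $j=3$.

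By Stokes' theorem, these two semipositive forms have integral zero over $D$. So $\omega_1\wedge\omega_2$ and $\omega_1\wedge\omega_3$ vanish on the smooth locus of $D$. The $\omega_j$ span the two-dimensional cotangent spaces of this locus, hence $\omega_1$ vanishes on it. Thus $z$ is locally constant along the smooth locus, which is connected. ∎

**Theorem 4.2.3.** *For each $\ell\ge1$, the threefolds $X_k$ fall into infinitely many biholomorphism classes.*

*Proof.* **Step 1.** We claim that $X_k$ contains at most two Hopf surfaces. Let $D\ne\mathcal H_k$ be an irreducible compact surface in $X_k$. Then $D-\mathcal H_k$ is an irreducible surface in $Y-E$. By the Remmert–Stein theorem its closure in $Y$ is analytic, and by Lemma 4.2.2 this closure is some $S_{z_0}$.

If $S_{z_0}\ne S_0$, then $D=S_{z_0}$ is covered by $\mathbb C^2$, so it is not a Hopf surface. The only remaining candidates are $\mathcal H_k$ and the closure of $S_0-E$.

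**Step 2.** An isomorphism of diagonal Hopf surfaces lifts to an automorphism of $\mathbb C^2-\{0\}$. By Hartogs' theorem, the lift extends to an automorphism of $\mathbb C^2$ fixing the origin. So such a surface determines its two eigenvalues, up to order and simultaneous inversion.

We have $|\alpha_k|\ne1$, and $\alpha_k\to1$ as $|k|\to\infty$. Hence each isomorphism class occurs only finitely many times among the $\mathcal H_k$. By Step 1, the same is true of the $X_k$. ∎

This completes the proofs of Theorems A and B.

### 4.3. Further questions

**4.3.1.** The coordinate $z$ defines a holomorphic map from $Y$ to $\mathbb P^1=\mathbb C/(\mathbb Z[\zeta]\rtimes\langle\zeta\rangle)$. Near $E$ this map is given by $z^6$, which equals $p^6r$ in the coordinates (2). So it extends to a fibration $X_k\to\mathbb P^1$, whose general fibre is a complex torus.

The surface $\mathcal H_k$ is rationally homologous to zero. Therefore $X_k$ has no balanced metric, that is, no Hermitian form $\omega$ with $d(\omega^2)=0$. In contrast, small conifold smoothings of Kähler Calabi–Yau threefolds are balanced [FLY].

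**Problem 1.** Does $S^3\times S^3$ admit a Calabi–Yau structure with a balanced metric, or one satisfying the $\partial\bar\partial$-lemma?

**Problem 2.** Does $S^n\times S^n$ admit a complex structure with trivial canonical bundle for some odd $n\ge5$?
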